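\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IH}{\mathbb{H}}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\og}{\overline{g}}
\newcommand{\eps}{\varepsilon}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\vv}{\mathfrak{v}}
\newcommand{\zz}{\mathfrak{z}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\DIV}{div}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\numberwithin{equation}{section}

\title[Ricci flow near symmetric spaces]{Ricci flow near symmetric spaces of noncompact type: stability without decay}
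\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which Einstein symmetric spaces of noncompact type are stable under Ricci flow with respect to perturbations that are small only in $L^\infty$. Stability fails exactly when the de Rham decomposition contains a hyperbolic plane together with a second real or complex hyperbolic factor. In all other cases, including real and complex hyperbolic space, the flow exists for all time, stays close to the symmetric metric, and is asymptotically Einstein at the rate $t^{-1/2}$, which is optimal on $\IH^n$. We also give criteria for convergence. These results address two questions of Bamler, and they produce Einstein metrics with merely measurable conformal infinity.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{Stability of symmetric spaces}
Let $(M,\og)$ be a complete locally symmetric space of noncompact type with $\Ric_{\og}=\lambda\og$. We study the rescaled Ricci flow
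\begin{equation}\label{RF}
\partial_t g=-2\Ric_g+2\lambda g
\end{equation}
near $\og$ by means of the equivalent Ricci deTurck flow
\begin{equation}\label{DT}
\partial_t g=-2\Ric_g+2\lambda g+\LL_Y g,\qquad Y^k=g^{ij}(\Gamma^k_{ij}-\overline\Gamma{}^k_{ij}).
\end{equation}
Write $h_t=g_t-\og$. Call a de Rham factor of the universal cover $\tilde M$ \emph{flexible} if it is homothetic to a real or complex hyperbolic space. This includes $\IH^2$.

Bamler \cite{Ba2} proved stability under all $L^\infty$-small perturbations when there is no flexible factor. On $\IH^n$ $(n\ge3)$ and $\IC\IH^{2n}$ $(n\geq 2)$ he required $h_0$ to be the sum of a term bounded by $\eps/(1+r)$ and a term small in $L^q\cap L^\infty$. He asked whether the flow exists for all time without decay and when it converges \cite[Question 1.5]{Ba2}, and whether his first theorem holds on $\IH^3$ \cite[Question 1.6]{Ba2}. Our first theorem removes the decay assumption.

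\begin{Theorem}\label{A}
Assume that
\begin{equation}\tag{$*$}
\text{$\tilde M$ has no $\IH^2$-factor, or it has exactly one flexible factor.}
\end{equation}
There are $\eps_0>0$ and $C<\infty$, depending only on $\tilde M$, with the following property. If $g_0$ is a smooth metric with $\eps=\|h_0\|_{L^\infty}\le\eps_0$, then \eqref{DT}, and hence \eqref{RF}, has a solution for all $t\ge0$, and
\[
\|h_t\|_{L^\infty}\le C\eps\quad(t\ge0),\qquad
\|\partial_tg_t\|_{L^\infty}+\|\Ric_{g_t}-\lambda g_t\|_{L^\infty}\le \frac{C\eps}{\sqrt t}\quad(t\ge1).
\]
\end{Theorem}

Condition $(*)$ is necessary.

\begin{Theorem}\label{B}
Let $M$ be simply connected and suppose that $(*)$ fails. There are $\delta>0$ and metrics $g_0$, arbitrarily close to $\og$ in any $C^m$-norm, for which the solution of \eqref{DT} reaches $\|h_t\|_{L^\infty}=\delta$ in finite time. These solutions descend to a quotient with fundamental group $\mathbb Z$ on which the shortest noncontractible loop shrinks by a definite factor.
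\end{Theorem}

So the instability is not an effect of the gauge. To discuss convergence, let $\MM\phi(x)$ be the supremum of the averages of $\phi$ over the balls $B_R(x)$, $R\ge1$. If $M$ is simply connected of rank one, we say that $g_0$ \emph{has a limit at} $\xi\in\partial_\infty M$ if $\MM|g_0-g^\xi|^2\to0$ along every ray ending at $\xi$, for some metric $g^\xi$ that is invariant under a Borel subgroup $AN$ and is $\eps_0$-close to $\og$.

\begin{Theorem}\label{C}
Assume that $\tilde M$ has no $\IH^2$-factor, and let $g_t$ be as in Theorem \ref{A}.
\begin{enumerate}[(a)]
\item If $M$ is simply connected and $\int_{B_1(x)}|h_0|\to0$ as $x\to\infty$, then $g_t\to\og$ uniformly with all derivatives.
\item If $h_0\in L^2(M)$, for instance if $\vol M<\infty$, then $g_t\to\og$ smoothly on compact sets.
\item If $M$ is $\IH^n$ or $\IC\IH^{2n}$ and $g_0$ has a limit at almost every $\xi$, then $g_t$ converges to an Einstein metric, smoothly on compact sets.
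\item If $M=\IH^3$, then the Ricci flow converges to $\IH^3$ in the pointed Cheeger--Gromov sense, with no further assumption.
\end{enumerate}
\end{Theorem}

Part (a) needs no rate of decay, and it covers the perturbations allowed in \cite[Theorem 1.2]{Ba2}. For hyperbolic manifolds of finite volume, (b) is due to Ye \cite{Ye} and Bamler \cite{Ba1}, with a smallness constant that depends on the manifold. A decay-free theorem on $\IH^n$ was proposed in \cite{Ba1} as a way to make this constant independent of the volume. Here it depends only on $n$. Other stability theorems for hyperbolic and asymptotically hyperbolic spaces \cite{LY,SSS,Wu,QSW,KY} assume decay or integrability. For $\IH^2$ itself much more is known \cite{GT}.

\begin{Corollary}\label{D}
Let $n\geq3$ and $\og=y^{-2}(dy^2+dx^2)$ on $\IR^{n-1}\times\IR_+$. Let $\gamma$ be a measurable metric on $\IR^{n-1}$ that is sufficiently close to $dx^2$ in $L^\infty$, with conformal factor normalized by $\tr\gamma^{-1}=n-1$. Then there is an Einstein metric $g$, uniformly close to $\og$, such that $y^2g$ tends nontangentially to $dy^2+\gamma(\xi)$ at almost every $\xi$.
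\end{Corollary}

For $C^{2,\alpha}$-small data this is the theorem of Graham and Lee \cite{GL}, which was recovered by Ricci flow in \cite{QSW}. See \cite{BL} for $C^{1,1}$ examples. For $n=3$ it is an instance of the measurable Riemann mapping theorem.

\begin{Proposition}\label{E}
On $\IH^n$, $n\ge3$, there are arbitrarily small perturbations for which the solution of \eqref{RF} does not converge pointwise and $\limsup_{t\to\infty}\sqrt t\,\|\Ric_{g_t}-\lambda g_t\|_{L^\infty}>0$.
\end{Proposition}

Thus on $\IH^3$ the Cheeger--Gromov convergence in \cite[Theorem 1.1]{Ba2} holds, while the convergence of the diffeomorphisms, also asserted there, can fail. We do not know whether the flow exists for all time when $(*)$ fails, and we do not claim that the condition in (c) is necessary.

\subsection{A comparison estimate}
The convergence results come from a pointwise estimate for differences of solutions.

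\begin{Theorem}\label{F}
Let $M$ be simply connected with no $\IH^2$-factor. There are invariant kernels $\Lambda_t\ge0$, $t\geq3$, with $\int\Lambda_t(x,y)\,dy\le C$ and $\sup\Lambda_t\to0$, such that any two solutions as in Theorem \ref{A} satisfy
\[
|g_t-g'_t|^2(x)\le\int_M\Lambda_{t-s}(x,y)\,|g_s-g'_s|^2(y)\,dy\qquad(t\ge s+3),
\]
provided that $s\ge1$ or that $|\nabla g'|\le1$ on $M\times[0,1]$.
\end{Theorem}

\subsection{Outline of the paper}
The linearized flow fails to decay because of the cusp deformations identified in \cite{Ba2}. In suitable coordinates, the cusp component of $h$ solves the \emph{scalar} heat equation up to two errors. One is a derivative along horospheres, and the heat kernel damps it exponentially. The other is quadratic in the deviation of $h$ from a constant cusp deformation, and it is controlled by a Carleson-type integral. Such integrals were brought to Ricci flow by Koch and Lamm \cite{KL} and applied to cusps in \cite{Ba1}. The instability in Theorem \ref{B} reflects a known feature of harmonic Ricci flow on surfaces: the Hopf differential moves the conformal structure \cite{BR}.

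Section \ref{s2} collects preliminaries. Section \ref{s3} constructs the coordinates, section \ref{s4} proves the heat kernel estimate, and section \ref{s5} contains the nonlinear estimates. The main theorems are proved in section \ref{s6}.

\section{Analytical preliminaries}\label{s2}
Unless stated otherwise $M$ is simply connected, and $c,C>0$ depend only on $M$. Norms and $\nabla$ refer to $\og$.

\subsection{Ricci deTurck flow}
If $g_t$ solves \eqref{DT} and $\Psi_t$ is the flow of $-Y$, then $\Psi_t^*g_t$ solves \eqref{RF}. By \cite{Shi}, the right side of \eqref{DT} is
\begin{multline}\label{shi}
\FF(h)_{ij}=g^{ab}\nabla_a\nabla_bg_{ij}-g^{ab}\og^{pq}(g_{ip}\overline R_{jaqb}+g_{jp}\overline R_{iaqb})+2\lambda g_{ij}
+\tfrac12g^{ab}g^{pq}\big(\nabla_ig_{pa}\nabla_jg_{qb}\\
+2\nabla_ag_{jp}\nabla_qg_{ib}-2\nabla_ag_{jp}\nabla_bg_{iq}-2\nabla_jg_{pa}\nabla_bg_{iq}-2\nabla_ig_{pa}\nabla_bg_{jq}\big),
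\end{multline}
where $\og^{ab}\overline R_{iajb}=\lambda\og_{ij}$. Its linearization at $0$ is $-L$, where $L=\nabla^*\nabla-2\Rm$ is the Einstein operator. More generally, at an Einstein metric $g$ with $Y=0$ the linearization is
\begin{equation}\label{lin}
w\longmapsto-L_gw+\LL_Vg,\qquad V^k=-w^{ij}(\Gamma^k_{ij}-\overline\Gamma{}^k_{ij}).
\end{equation}

We use the standard short-time theory \cite{Sim,SSS,KL}, which also applies on quotients. If $\|h_0\|_{L^\infty}$ is small, there is a solution on $[0,2]$ with $|\nabla^mh_t|\le C_mt^{-m/2}\|h_0\|_{L^\infty}$. These estimates can be restarted as long as $h$ stays small.

\subsection{Radial kernels}
A \emph{radial kernel} is an integrable kernel $q(x,y)\ge0$ that is invariant under the identity component of the isometry group. We write $q\phi=\int q(\cdot,y)\phi(y)\,dy$ and $\|q\|=q1$. Radial kernels commute with each other and with the Laplacian, since a symmetric space is a Gelfand pair. Examples are the scalar heat kernel $P_t$ and
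\[\Theta(x,y)=\exp\big(-A\sqrt{1+d^2(x,y)}\,\big)\]
for a large constant $A$. Note that $|\nabla\Theta|\le A\Theta$ and $P_1\le C\Theta$. For time-dependent kernels put $(m*\phi)_t=\int_0^tm_{t-s}\phi_s\,ds$.

\begin{Lemma}\label{smooth}
Let $w$ be a bounded solution on $M\times[t,t+1]$ of a linear system whose principal part is close to that of the heat operator, and whose coefficients have bounded derivatives of all orders. Then
\[\Theta|w_{t+1}|^2\le C\Theta|w_t|^2,\qquad|\nabla^mw_{t+1}|^2\le C_m\Theta|w_t|^2.\]
The first inequality also holds on $[0,1]$ for the difference $w=g-g'$ of two small solutions of \eqref{DT} with $|\nabla g'|\le1$.
\end{Lemma}
\begin{proof}
Multiply by $\Theta(x,\cdot)w$, integrate by parts and use Gronwall's lemma. Interior estimates then give the second inequality. In the last case \eqref{shi} gives
$\partial_tw=\nabla_a(g^{ab}\nabla_bw+O(|w|))+O(|w|+|\nabla w|+|\nabla w|^2)$,
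and the term $|w||\nabla w|^2$ is absorbed because $w$ is small.
\end{proof}

The same argument gives uniqueness, and hence preservation of symmetries, for initial data with bounded derivatives.

\subsection{Known heat kernel bounds}
Let $K_t=e^{-tL}$. For invariant operators, $\|\cdot\|$ denotes the operator norm on $L^\infty$, which is comparable to the $L^1$-norm of the kernel. We quote the following from \cite[Theorems 4.1, 4.3, Proposition 5.1, Lemma 5.2]{Ba2}.
\begin{enumerate}[(i)]
\item If $M$ has no flexible factor, then $\|K_t\|\le Ce^{-ct}$.
\item If $M=\IH^n$ $(n\ge3)$ or $\IC\IH^{2n}$ $(n\ge2)$, then $\|K_t\|\le C$.
\item If $M$ has no $\IH^2$-factor, then $L\ge c$ on $L^2$, on $M$ and on all its quotients.
\item If $M$ has rank one, then $\|e^{-t\nabla^*\nabla}\|\le Ce^{-ct}$ on $1$-forms.
\end{enumerate}
For (iv), both constants in \cite[Theorem 4.1]{Ba2} are positive: $\lambda_B\ge|\lambda|$ by Bochner's formula, and $\lambda_L>0$ because there is no parallel vector field.

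\section{The geometry of cusp deformations}\label{s3}
Until subsection \ref{bers} we assume that $M$ has no $\IH^2$-factor. Write $M=M_0\times M_1\times\dots\times M_k$, where $M_1,\dots,M_k$ are the flexible factors.

\subsection{The solvable model}
Identify each $M_j$, $j\geq1$, with a Borel subgroup $S_j$. Its Lie algebra is $\IR H_j\oplus\vv_j\oplus\zz_j$, where $\vv_j$ and $\zz_j=[\vv_j,\vv_j]$ are the positive root spaces. We have $\dim\zz_j=0$ in the real case and $\dim\zz_j=1$ in the complex case. Put $\vv=\bigoplus\vv_j$ and $\zz=\bigoplus\zz_j$. Let $X_i$ be a left-invariant orthonormal frame of $\vv\oplus\zz$ adapted to the root spaces, so that $[H_j,X_i]=\alpha_iX_i$ with $\alpha_i>0$ for $X_i$ in the $j$-th factor. The $X_i$ are divergence free.

Let $\partial$ be the metric connection that makes left-invariant fields parallel and is the Levi-Civita connection along $M_0$. Let $\Delta$ be its Laplacian; along the $S_j$ this is the scalar Laplacian acting on components. We have $\nabla_{H_j}=\partial_{H_j}$ and $\nabla_{X_i}=X_i+k_i$ with constant skew endomorphisms $k_i$. Hence
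\begin{equation}\label{L}
L=-\Delta-2\sum_ik_iX_i+S_{par},\qquad S_{par}=-\sum_ik_i^2-2\Rm.
\end{equation}
By \cite[Proposition 5.1, Lemma 5.12]{Ba2}, $S_{par}\ge0$ on $\Sym_2T^*M_j$. Its kernel $\NN_j$ consists of the trace-free symmetric forms on $\vv_j$, which in the complex case must also anticommute with the complex structure. Viewed as endomorphisms and extended by zero, these are derivations of the Lie algebra. Let $\Pi$ be the fibrewise orthogonal projection onto $\NN=\bigoplus\NN_j$.

Let $\iota$ be the isometric automorphism that equals $-1$ on $\vv$ and $+1$ on its orthogonal complement. It fixes $\NN$ pointwise, so $\Pi$ annihilates $\iota$-odd tensors. If $X_i\in\vv$, then $k_i$ reverses $\iota$-parity. If $X_i\in\zz$, then $X_i$ is a combination of commutators of fields in $\vv$. So for every section $W$ of $\NN$,
\begin{equation}\label{LW}
(L+\Delta)W=\sum X_iF^i+G,\qquad\Pi G=0,\qquad|F|+|G|\le C|\partial W|.
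\end{equation}

\subsection{A normal form}
For small $u\in\NN$ consider the automorphism $\varphi=\exp(\frac12u+\sum\tau_j\ad H_j)$, acting fibrewise on tensors. The left-invariant metric $\varphi^*\og$ is isometric to $\og$. If the $X_i$ are eigenvectors of $\varphi$, its Levi-Civita connection sends $(X_i,X_i)$ to $\alpha_i|\varphi X_i|^2H_j$. So its deTurck field is
\begin{equation}\label{Y}
Y=\sum_j\tr\big(\ad H_j\,(1-\varphi^{-2})\big)H_j.
\end{equation}
By the implicit function theorem there are unique smooth $\tau_j(u)=O(|u|^2)$ for which $Y=0$. Call the resulting automorphism $\varphi_u$. Then $g_u=\varphi_u^*\og$ is a stationary solution of \eqref{DT}.

We introduce the fibrewise coordinates $\eta=u+v$, with $u=\Pi\eta$, by
\[g=\varphi_u^*(\og+v).\]
The map $\Phi:\eta\mapsto h$ is a local diffeomorphism with $d\Phi_0=\mathrm{id}$. For any symmetric tensor $w$ put
\[Dw=\big((1-\Pi)w,\ \partial w,\ \partial^2w\big).\]

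\begin{Lemma}\label{normal}
In these coordinates \eqref{DT} reads
\[(\partial_t+L)\eta=\sum X_iF^i+G+f,\qquad\Pi G=0.\]
Here $F^i$ is linear in $(v,\partial\eta)$ and $G$ is linear in $D\eta$, with coefficients that are smooth in $u$ and vanish at $u=0$. The term $f$ is a smooth function of $(u,D\eta)$ with $|f|\le C|D\eta|^2$.
\end{Lemma}
\begin{proof}
The velocity $\partial_t\eta$ is a smooth function of $(u,D\eta)$, and it vanishes when $D\eta=0$. By Taylor's theorem it equals $\mathcal A_u\eta+O(|D\eta|^2)$. Here $\mathcal A_u$ is the linearized operator at the constant $u$, with coefficients evaluated at $u=\Pi\eta$, and $\mathcal A_0=-L$. Put $G=(1-\Pi)(\mathcal A_u-\mathcal A_0)\eta$.

To compute $\Pi\mathcal A_u$, fix $u$. Let $B=(\varphi_u^*)^{-1}d\Phi_u$. This map is the identity on $\ker\Pi$, so $\Pi B=\Pi B\Pi$, and it commutes with $\iota$. The fields $H_j$ and $X_i^u=\varphi_u^{-1}X_i$ are $g_u$-orthonormal and have the same brackets as $H_j$ and $X_i$. So \eqref{lin} gives
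\[B\mathcal A_uw=-L(Bw)+\LL_V\og,\]
where on the right every derivative $X_i$ is replaced by $X_i^u$, and $V$ depends linearly, algebraically and $\iota$-equivariantly on $w$. For $a\in\NN$ we have
\[\langle\LL_V\og,a\rangle=2\sum_i\langle\partial_{X_i}V,aX_i\rangle-2\tr(a\ad V).\]
The last trace vanishes, because $a$ is trace-free on each $\vv_j$ and $\ad X_i$ raises the root. Together with \eqref{L} and $\Pi S_{par}=0$, this yields
\[\Pi\mathcal A_uw=\Delta\Pi w+\sum c_{ii'}(u)X_iX_{i'}\Pi w+\sum c_i(u)X_iw.\]
If $X_i\in\vv$, then $c_i(u)$ vanishes on $\NN$ by $\iota$-parity. If $X_i\in\zz$, we write $X_i$ in terms of commutators. So $\Pi(\mathcal A_u-\mathcal A_0)\eta$ is a sum of terms $c(u)X_iX_{i'}u$ and $c(u)X_iv$ with $c(0)=0$. Moving $X_i$ in front of $c(u)$ costs $O(|D\eta|^2)$.
\end{proof}

\section{The heat kernel along horospheres}\label{s4}
The semigroup $K_t$ does not decay, but it damps the first two terms in Lemma \ref{normal}.

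\begin{Lemma}\label{decay}
We have $\|K_tX_i\|\le Ct^{-1/2}e^{-ct}$ and $\|K_t(1-\Pi)\|\le Ce^{-ct}$.
\end{Lemma}
\begin{proof}
For $t\le1$ use the Gaussian bounds \cite[Proposition 2.5]{Ba2}. Let $t\geq1$.

First let $M=S_1$, and let $\kappa_t(x,y)$ be the kernel of $K_t$ or of $P_t$ in the left-invariant frame. By (ii), (iii) and the semigroup property, $\kappa_t$ and its first derivatives are bounded by a radial kernel $q_t$ with $\|q_t\|\le C$ and $\|q_t(o,\cdot)\|_{L^2}\le Ce^{-ct}$, where $o$ is the identity. We must bound the $L^1$-norm of $X_i\kappa_t(o,\cdot)$.

We have $y\exp(sX_i)=\exp(s\Ad(y)X_i)\,y$, and $\kappa_t$ is left-invariant. So the derivative can be moved to the first variable:
\[|X_i\kappa_t(o,\cdot)|(y)\le C\min\{1,|\Ad(y)X_i|\}\,q_t(o,y).\]
The rays $s\mapsto y\exp(sH_1)$ share an endpoint $\xi$. Let $\vartheta$ be the angle at $o$ between $y$ and $\xi$, and let $r=d(o,y)$. By comparison with a hyperbolic plane, the ray from $y$ contains a point $y'=y\exp(sH_1)$ with $d(o,y')\le C(1+|\log\vartheta|)$. Then $s\ge r-d(o,y')$, and
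\[|\Ad(y)X_i|=e^{-\alpha_is}|\Ad(y')X_i|\le e^{-\alpha_is+Cd(o,y')}\le C\vartheta^{-C}e^{-\alpha_ir}.\]
Hence the average of $\min\{1,|\Ad(y)X_i|\}$ over the sphere of radius $r$ is at most $Ce^{-cr}$. Therefore
\[\int|X_i\kappa_t(o,\cdot)|\le C\int q_te^{-cr}\le C\|q_t\|_{L^2}(\vol B_{c't})^{1/2}+Ce^{-cc't}.\]
This decays exponentially if $c'$ is small.

In general, $K_t$ preserves the blocks $\Sym_2T^*M_j$ and the mixed blocks. On $\Sym_2T^*M_0$ and on the mixed blocks, its kernel and the derivatives of its kernel decay exponentially in $L^1$, by (i), (iv) and Kato's inequality. On $\Sym_2T^*M_j$, $j\ge1$, the kernel is the product of the kernel of $M_j$ with the scalar heat kernels of the other factors, and $X_i$ acts on one flexible factor. This proves the first estimate. On the latter block, \eqref{L} gives
\[K_t=P_te^{-tS_{par}}+2\sum_i\int_0^tK_{t-s}X_ik_iP_se^{-sS_{par}}\,ds.\]
Since $|e^{-sS_{par}}(1-\Pi)|\le e^{-cs}$, the second estimate follows.
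\end{proof}

These two operators are not radial. The next step replaces them by radial kernels, which commute with $P_t$.

\begin{Proposition}\label{duhamel}
There are radial kernels $m_t$ with $\int_0^\infty\|m_t\|\,dt<\infty$ such that every bounded solution of $(\partial_t+L)Z=\sum X_iF^i+G$ with $\Pi G=0$ and $\Pi Z_0=0$ satisfies
\[|Z_t|^2\le m_t|Z_0|^2+\big(m*(|F|^2+|G|^2)\big)_t.\]
\end{Proposition}
\begin{proof}
Let $T_t$ be $K_tX_i$ or $K_t(1-\Pi)$, and put $a_t=1+t^{-1/2}$. The kernel of $T_t$ is bounded by a radial kernel $q_t$ with $\|q_t\|\le Ca_t$. By Cauchy--Schwarz and Lemma \ref{decay},
\[|T_t\phi|^2\le C\|T_t\|\,q_t|\phi|^2\le Ca_te^{-ct}q_t|\phi|^2.\]
For $K_t(1-\Pi)$ the factor $a_t$ can be omitted. Insert this into Duhamel's formula and apply Cauchy--Schwarz in time. The claim follows with $m_t=Ce^{-ct/2}q_t$.
\end{proof}

\section{Analysis of the nonlinear equation}\label{s5}
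\subsection{The difference of two solutions}
\begin{Proposition}\label{main}
There are $\delta>0$ and radial kernels $\tilde m_t$ with $\int\|\tilde m_t\|\,dt<\infty$ such that the following holds. Let $\eta,\eta'$ be solutions on $M\times[0,T]$ with bounded derivatives, each satisfying
\begin{equation}\label{boot}
|\eta|+|D\eta|\le\delta,\qquad P*|D\eta|^2\le\delta^2.
\end{equation}
Put $w=\eta-\eta'$ and $I_t=\Theta P_t(|w_0|^2+|\partial w_0|^2)$. Then
\[\Theta|w|^2+\Theta P*|Dw|^2\le C(I+\tilde m*I).\]
\end{Proposition}
\begin{proof}
The constants below do not depend on $\delta$. Put $\rho^2=|D\eta|^2+|D\eta'|^2$ and $\sigma=\delta|Dw|+\rho|w|$. Subtracting the two equations given by Lemma \ref{normal}, we get $(\partial_t+L)w=\sum X_iF^i+G+f$ with $\Pi G=0$ and
\[|F|+|\partial F|+|G|\le C\sigma,\qquad|f|\le C\rho(|Dw|+\rho|w|)\le C\sigma.\]
Write $w=W+Z$, where
\[(\partial_t-\Delta)W=\Pi f,\qquad W_0=\Pi w_0.\]
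Then $W$ is a section of $\NN$, so $|(1-\Pi)w|\le|Z|$. Abbreviate $[\phi]=\Theta P*\phi$, and set
\[\EE=\big[\,|Dw|^2+|Z|^2+\delta^{-2}\rho^2|W|^2\,\big].\]
Since $\rho\le2\delta$, we have $[\sigma^2]+\delta[\,|W||f|\,]\le C\delta^2\EE$.

\emph{Step 1: the scalar part.} We use a weight, as in Uchiyama's proof of the Carleson embedding. Let $\phi=\delta^{-2}P*\rho^2\in[0,2]$ and $\omega=(1+\phi)^{-1/3}$. As a function of $\phi$, this weight satisfies $\omega''=4(\omega')^2/\omega$. Hence
\[4|\omega'||\nabla\phi||W||\partial W|\le\omega|\partial W|^2+\omega''|\nabla\phi|^2|W|^2,\]
and therefore
\[(\partial_t-\Delta)(\omega|W|^2)+\omega|\partial W|^2+|\omega'|\delta^{-2}\rho^2|W|^2\le2\omega|W||f|.\]
Both $\omega$ and $|\omega'|$ are bounded above and below, so
\begin{equation}\label{e1}
\Theta|W|^2+\big[\,|\partial W|^2+\delta^{-2}\rho^2|W|^2\,\big]\le C(I+\delta\EE).
\end{equation}

\emph{Step 2: the remainder.} We have
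\[(\partial_t+L)Z=\sum X_iF^i+G+(1-\Pi)f-(L+\Delta)W.\]
By \eqref{LW} and Proposition \ref{duhamel}, $|Z_t|^2\le m_t|w_0|^2+C(m*(\sigma^2+|\partial W|^2))_t$. Radial kernels commute, so \eqref{e1} gives
\begin{equation}\label{e2}
[\,|Z|^2\,]\le C\,m*(I+\delta\EE).
\end{equation}
The equation for $Z$ also gives
$(\partial_t-\Delta)|Z|^2+|\partial Z|^2\le C(|Z|^2+|\partial W|^2+\sigma^2)$. Thus
\begin{equation}\label{e3}
\Theta|Z|^2+[\,|\partial Z|^2\,]\le I+C\big[\,|Z|^2+|\partial W|^2+\sigma^2\,\big].
\end{equation}

\emph{Step 3: second derivatives.} Let $R=(\partial_t-\Delta)w$. By \eqref{L}, $|R|\le C(|\partial w|+|Z|+\sigma)$. Commuting $\partial$ with $\Delta$, we find
\[(\partial_t-\Delta)|\partial w|^2+|\partial^2w|^2\le2\DIV\langle R,\partial w\rangle+C(|R|^2+|\partial w|^2).\]
Apply $\Theta$, and integrate the divergence by parts using $|\nabla\Theta|\le A\Theta$. This gives
\begin{equation}\label{e4}
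[\,|\partial^2w|^2\,]\le I+C\big[\,|\partial w|^2+|Z|^2+\sigma^2\,\big].
\end{equation}

Substituting \eqref{e1}--\eqref{e4} into one another in this order, we obtain
\[\Theta|w|^2+\EE\le C(I+m*I)+C\delta(\EE+m*\EE).\]
Let $\kappa=(2\int\|m_t\|\,dt)^{-1}$. For small $\delta$ it follows that $\Theta|w|^2+\EE\le C(I+m*I)+\kappa\,m*\EE$. Since $\EE$ is bounded, iteration proves the claim with $\tilde m=\sum_{l\ge1}\kappa^{l-1}m^{*l}$.
\end{proof}

\subsection{The hyperbolic plane}\label{bers}
On $(\IH^2,\overline\gamma)$, with $\lambda=-1$, the neutral modes are of a different kind. On pure trace tensors $L=-\Delta+2$. On trace-free tensors $L=2\DIV^*\DIV$, where $\DIV^*$ takes trace-free values, and $2\DIV\DIV^*=\nabla^*\nabla+1$. There we have $\partial_tK_t=-2\DIV^*e^{-t(\nabla^*\nabla+1)}\DIV$. By (iv), $K_t$ converges to an operator $\Pi$ with an integrable invariant kernel, and
\begin{equation}\label{H2}
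\|K_t(1-\Pi)\|\le Ce^{-(1+c)t}.
\end{equation}
This $\Pi$ projects onto the bounded trace-free, divergence-free tensors, that is, onto the real parts of bounded holomorphic quadratic differentials. The role of the coordinate $u$ will be played by the Bers embedding.

\begin{Lemma}\label{Bers}
There are a radial kernel $\theta$ and a smooth map $b$, from metrics $\gamma$ that are $C^2$-close to $\overline\gamma$ to bounded symmetric tensors, with the following properties.
\begin{enumerate}[(a)]
\item $db_\gamma(\phi\gamma+\LL_V\gamma)=0$ if $\phi$ and $V$ are bounded with all derivatives.
\item $b(\overline\gamma)=0$ and $db_{\overline\gamma}=\Pi$.
\item $|db_\gamma(a)|\le\theta|a|$ and $|d^2b_\gamma(a,a')|^2\le(\theta|a|^2)(\theta|a'|^2)$. A further derivative in a direction $a''$ multiplies the bound for $|db_\gamma|$ or $|d^2b_\gamma|$ by at most $C\|a''\|_{C^2}$.
\end{enumerate}
\end{Lemma}
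\begin{proof}
Fix $x\in\IH^2$ and use the disc model centred at $x$. Let $\mu$ be the Beltrami coefficient of $\gamma$, extended by zero. Let $F(z)=z+b_1/z+\dots$ be the principal solution of $F_{\bar z}=\mu F_z$. Recall from \cite{Ah} that $F_z=(1-T\mu)^{-1}1$, where the Beurling transform $T$ is symmetric and bounded on $L^p$ for $1<p<\infty$. Moreover $b_1=\frac1\pi\int\mu F_z$, with respect to Euclidean area. Under rotations $b_1$ transforms as a trace-free tensor at $x$. We let $b(\gamma)(x)$ be a fixed multiple of this tensor. Differentiation gives
\[db_1(\nu)=\frac1\pi\int\nu F_z^2,\qquad d^2b_1(\nu,\nu')=\frac2\pi\int\nu F_z\,(1-T\mu)^{-1}T(\nu'F_z).\]

For small $\mu$, the function $F_z$ is bounded in $L^6$ of the disc. A hyperbolic unit ball at distance $r$ from $x$ has Euclidean area comparable to $e^{-2r}$. By H\"older's inequality and interior Schauder estimates, $|F_z|^2\le Ce^{2r/3}$ on this ball. So the first two bounds in (c) hold with $\theta=Ce^{-4r/3}$, which is integrable on $\IH^2$. The last assertion of (c) follows from Cauchy's estimate, since $b_1$ is holomorphic in $\mu$.

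The flow of $V$ consists of bi-Lipschitz maps of bounded displacement. These extend by the identity to quasiconformal maps of the plane. Precomposing $F$ with them does not change $b_1$, and neither does a conformal change of $\gamma$. This proves (a).

In particular $db_{\overline\gamma}L=0$, so $db_{\overline\gamma}=db_{\overline\gamma}\Pi$. On the range of $\Pi$ we have $\nu=(1-|z|^2)^2\overline\phi$ with $\phi$ holomorphic, and $\frac1\pi\int\nu=\frac13\nu(0)$. This gives (b) for a suitable choice of the multiple.
\end{proof}

\section{Proofs of the main theorems}\label{s6}
\subsection{Proof of Theorems \ref{A} and \ref{F} without $\IH^2$-factors}\label{noH2}
The a priori estimates can be proved for the lift of the solution, so let $M$ be simply connected. We start the clock at time $1$, when all derivatives of $\eta$ are $O(\eps)$.

As long as \eqref{boot} holds, Proposition \ref{main} with $\eta'=0$ gives $\Theta|\eta|^2+\Theta P*|D\eta|^2\le C\eps^2$. By Lemma \ref{smooth}, $|\eta|+|D\eta|\le C\eps$. Since $P_1\le C\Theta$, we also have
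\begin{equation}\label{carl}
(P*|D\eta|^2)_t\le\sup|D\eta|^2+C(\Theta P*|D\eta|^2)_{t-1}\le C\eps^2,
\end{equation}
where the second term is omitted for $t\le1$. For small $\eps_0$ these bounds strictly improve \eqref{boot}. So the solution exists for all time and $|h_t|\le C\eps$.

We return to the original time. Given two solutions, apply Lemma \ref{smooth} on $[s,s+2]$, Proposition \ref{main} on $[s+2,t-1]$, and Lemma \ref{smooth} on $[t-1,t]$. This proves the estimate of Theorem \ref{F} with
\begin{equation}\label{Lambda}
\Lambda_t=C\Theta^2\big(P_{t-3}+(\tilde m*P)_{t-3}\big).
\end{equation}
The mass of $\Lambda_t$ is bounded. Since $\sup\Theta P_t\to0$, dominated convergence gives $\sup\Lambda_t\to0$.

Take $g'_t=g_{t+\tau}$ and let $\tau\to0$. We get $|\partial_th_t|^2\le\Lambda_{t-s}|\partial_sh_s|^2$. Now integrate over $s\in[1,t-3]$, and use $|\partial_sh|\le C|D\eta|$ and \eqref{carl}. The result is
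\[(t-4)|\partial_th_t|^2\le C\eps^2.\]
By Lemma \ref{smooth}, $|\nabla^m\partial_th|\le C_m\eps t^{-1/2}$ for $t\geq1$.

Finally, the contracted Bianchi identity applied to \eqref{DT} gives
\[\Delta_gY+\Ric_g(Y)=\DIV_g\partial_tg-\tfrac12\nabla\tr_g\partial_tg.\]
Here $Y$ is bounded and $\Ric_g\le\frac\lambda2g$. The maximum principle and interior estimates yield
\begin{equation}\label{Ydecay}
|Y|+|\nabla Y|\le C\eps t^{-1/2}.
\end{equation}
The bound on $\Ric_g-\lambda g$ now follows from \eqref{DT}. \qed

\subsection{Proof of Theorem \ref{A} for $\IH^2\times M_0$}
Here $M_0$ has no flexible factor and may be a point. We normalize $\lambda=-1$ and again start the clock at time $1$. The symbols $\nabla^0,\Delta_0,P^0$ refer to $M_0$. Suppose that $\delta=\eps+\sup_{[0,T]}\|h\|_{L^\infty}$ is small.

Let $\gamma$ be the $\IH^2$-block of $g$, and let $h'$ be the remaining blocks of $h$. Put
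\[\zeta=(\nabla^0\gamma,h'),\qquad|\zeta|_2=|\zeta|+|\nabla\zeta|+|\nabla^2\zeta|.\]
In each gradient term of \eqref{shi}, every contraction joins the two factors $\nabla g$. So the $\IH^2$-block of the equation is
\begin{equation}\label{gam}
(\partial_t-\Delta_0)\gamma=\FF_{\IH^2}(\gamma-\overline\gamma)+O(|\zeta|_2^2).
\end{equation}
Apply $\nabla^0$ to this block. Use also that $\FF$ has no other blocks at a product metric $\gamma+\og|_{M_0}$. It follows that $\zeta$ solves a homogeneous linear system as in Lemma \ref{smooth}, of the form
\begin{equation}\label{zeta}
(\partial_t+\hat L)\zeta=O(\delta|\zeta|_2).
\end{equation}
Here $\hat L=L$ on $h'$. On $\nabla^0\gamma$ we have $\hat L=L_{\IH^2}-\Delta_0-1$, where the $-1$ comes from commuting $\nabla^0$ with $\Delta_0$.

Let the projection $\Pi$ of subsection \ref{bers} act on the $\IH^2$-block and on $\nabla^0\gamma$, and by zero on $h'$. By \eqref{H2}, (i), (iv) and Kato's inequality, $K_t(1-\Pi)$ and $e^{-t\hat L}(1-\Pi)$ are bounded by radial kernels of mass at most $Ce^{-ct}$. Define
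\[\|\phi\|_*^2=\sup_{M\times[0,T]}P^0*|\phi|^2.\]
Radial kernels commute with $P^0$, so they act boundedly for this norm. Lemma \ref{smooth} and Duhamel's formula give
\[\big\||\zeta|_2\big\|_*\le C(\eps+\|\zeta\|_*),\qquad\|(1-\Pi)\zeta\|_*\le C\eps+C\delta\|\zeta\|_*.\]

Put $u=b(\gamma)$ on each slice $\IH^2\times\{y\}$. By Lemma \ref{Bers},
\[|u-\Pi h|\le C\delta^2,\qquad\|\nabla^0u-\Pi\zeta\|_*\le C\delta\|\zeta\|_*.\]
The term $\FF_{\IH^2}$ in \eqref{gam} is annihilated by $db_\gamma$. Hence
\[(\partial_t-\Delta_0)u=f,\qquad|f|\le C\theta|\zeta|_2^2.\]
Applying $P^0*$ to the equations for $u$ and $|u|^2$, and using $|u|\le C\delta$, we obtain
\[|u|\le C\eps+C(\eps+\|\zeta\|_*)^2,\qquad\|\nabla^0u\|_*^2\le C\eps^2+C\delta(\eps+\|\zeta\|_*)^2.\]
Together these estimates give $\|\zeta\|_*\le C\eps$, and then $|u|\le C\eps$. Duhamel's formula also gives $|(1-\Pi)h|\le C\eps+C\delta^2$. So $\delta\le C\eps+C\delta^2$. By continuity the solution exists for all time, with $\delta\le C\eps$.

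For the rate, denote time derivatives by dots and put
\[\varpi=\sqrt{1+t},\qquad N=\sup_{[0,T]}\varpi\|\dot h\|_{L^\infty}+\|\varpi\dot\zeta\|_*.\]
Differentiating \eqref{zeta} gives $(\partial_t+\hat L)\dot\zeta=O(\eps|\dot\zeta|_2+\|\dot h\|_{C^2}|\zeta|_2)$. Likewise $(\partial_t+L)\dot h=O(\eps\|\dot h\|_{C^2})$. By interior estimates,
\[\varpi\|\dot h\|_{C^m}+\big\|\varpi|\dot\zeta|_2\big\|_*\le C_m(\eps+N).\]
The weight $\varpi$ passes through exponentially decaying kernels. So Duhamel's formula and Lemma \ref{Bers} give, as before,
\[\sup\varpi|\dot h-\dot u|+\|\varpi(\dot\zeta-\nabla^0\dot u)\|_*\le C\eps(1+N),\qquad P^0*(\varpi|\dot f|)\le C\eps(\eps+N).\]
Here $\dot u$ and $\nabla^0\dot u$ are regarded as having no $h'$-component. Moreover $\|\dot u\|_*=\|\Delta_0u+f\|_*\le C\eps$. Now apply $P^0*$ to the identity
\[(\partial_t-\Delta_0)(\varpi^2|\dot u|^2)+2\varpi^2|\nabla^0\dot u|^2=|\dot u|^2+2\varpi^2\langle\dot u,\dot f\rangle.\]
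This yields $\sup\varpi^2|\dot u|^2+\|\varpi\nabla^0\dot u\|_*^2\le C\eps^2+C\eps N(\eps+N)$. Hence $N\le C\eps$. The curvature bound follows as in subsection \ref{noH2}. \qed

\subsection{Proof of Theorem \ref{B}}
Products are preserved by the flow, so we may assume that $M=\IH^2\times M_1$ with $M_1$ flexible, and that $\lambda=-1$.

Choose a cocompact group $\Gamma$ of isometries of $M_1$ and a smooth curve $z(s)$ of $\Gamma$-invariant stationary perturbations on $M_1$, with $z(0)=0$ and $q=z'(0)\ne0$. If $\dim M_1\ge3$, take $\Gamma=S_1$ and $z(s)=g_{su}-\og$. If $M_1=\IH^2$, take a closed surface and a nontrivial curve of hyperbolic metrics on it, pulled back so that the identity map to $\og$ is harmonic. In both cases $Lq=0$.

We work on $\Sigma\times M_1$, where $\Sigma$ is the hyperbolic annulus $dr^2+\cosh^2r\,d\vartheta^2$. All tensors will be invariant under $O(2)\times\Gamma$. The Sobolev spaces $H^m$ are formed with the measure $\cosh r\,dr$, averaged over $\Gamma\backslash M_1$, and $\|\cdot\|$ denotes the $L^2$-norm. Let
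\[\psi=\cosh^{-2}r\,dr^2-d\vartheta^2.\]
This tensor spans the invariant trace-free, divergence-free tensors on $\Sigma$, and it lies in $L^1$.

The operator $L$ is self-adjoint with kernel $\IR\psi$, and
\begin{equation}\label{gap}
\langle L\omega,\omega\rangle\ge c\|\omega\|_{H^1}^2\qquad\text{for }\omega\perp\psi.
\end{equation}
On the $\Sigma$-block this follows from the formulas in subsection \ref{bers} and the spectral gap of $\Gamma\backslash M_1$. On the mixed block it follows from Bochner's formula on $\Sigma$. On the $M_1$-block it follows from $L_{M_1}\ge0$ and $-\Delta_\Sigma\ge\frac14$.

The function $\chi=\arctan\sinh r$ is bounded and harmonic on $\Sigma$, and $\chi'=1/\cosh r$ lies in $L^2$. For large $m$, the map $(\eps,w)\mapsto\FF(z(\eps\chi)+w)$ is therefore smooth from a neighbourhood of $0$ in $\IR\times H^{m+2}$ to $H^m$. Its $\eps$-derivative at $0$ is $-L(\chi q)=0$. The implicit function theorem gives
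\[h(a,\eps)=z(\eps\chi)+a\psi+w(a,\eps),\qquad\FF(h(a,\eps))=\beta(a,\eps)\psi,\]
where $w\perp\psi$ and $w=O(a^2+\eps^2)$. We claim that near the origin
\begin{equation}\label{beta}
c\eps^2\le\beta(a,\eps)\le C\eps^2.
\end{equation}

The symmetry $r\mapsto-r$ shows that $\beta$ is even in $\eps$. By uniqueness, $h(a,0)$ changes only the metric of $\Sigma$, say to $\gamma=A^2dr^2+B^2d\vartheta^2$. Then $\beta\psi=\phi\gamma+\LL_Y\gamma$ for some function $\phi$. Pair this in $L^2(\gamma)$ with $(A/B)^2dr^2-d\vartheta^2$, which is trace-free and divergence-free for $\gamma$. This gives $\beta(a,0)=0$.

Next, by \eqref{shi}, the $\Sigma$-block of $\FF(z(\eps\chi))$ is $\frac12|\partial_rz(\eps\chi)|_g^2\,dr^2$. Since $\langle Lw,\psi\rangle=0$, we get
\[\beta(0,\eps)\|\psi\|^2=\tfrac12\eps^2\big\langle|q|^2(\chi')^2dr^2,\psi\big\rangle+O(\eps^3).\]
The coefficient of $\eps^2$ is positive. These three facts prove \eqref{beta}.

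Fix a small $\delta$, let $0<\eps\ll\delta$, and start the flow at $h(0,\eps)$. Consider it as long as $|h_t|\le\delta$. The difference $h_t-z(\eps\chi)$ solves a linear parabolic system with source and initial value in $H^m$, so it stays in $H^2$. Write
\[h_t=h(a(t),\eps)+\omega_t,\qquad\omega_t\perp\psi.\]
Since $\psi\in L^1$, we have $|a|\le C\delta$. The equation becomes
\[\partial_t\omega+\dot a\,(\psi+\partial_aw)=\beta\psi-L\omega+\mathcal R\omega,\]
where $\mathcal R$ is a second order operator whose coefficients are $O(\delta)$ in $C^2$. Pairing with $\psi$ and with $\omega$, and using \eqref{gap}, gives
\[\dot a=\beta+O(\delta\|\omega\|),\qquad\frac d{dt}\|\omega\|^2\le-c\|\omega\|^2+C\delta|\dot a|\,\|\omega\|.\]
Since $\omega_0=0$, it follows that $\|\omega\|\le C\delta\eps^2$, and then $\dot a\ge c\eps^2/2$. So $\|h_t\|_{L^\infty}$ reaches $\delta$ within time $C\eps^{-2}$.

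At that time $h_t-h(a,0)$ is uniformly $o(1)$ as $\eps\to0$, by interpolation. Hence $a\ge c\delta$. The squared length of the circles $\{r=0\}$ has then dropped from $1+o(1)$ to $1-a+O(a^2)+o(1)$. \qed

\subsection{Proof of Theorem \ref{C}}
(a) The function $\Theta|h_0|^2$ tends to $0$ at infinity. By \eqref{Lambda}, $\Lambda_t$ is $\Theta$ composed with a kernel of bounded mass whose supremum tends to $0$. So Theorem \ref{F} with $g'=\og$ and $s=0$ gives $h_t\to0$ uniformly. Interior estimates control the derivatives.

(b) By (iii), $\langle Lh,h\rangle\ge c\|h\|^2_{H^1}$. After an integration by parts, the nonlinear terms contribute at most $C\eps\|h\|_{H^1}^2$ to $\frac d{dt}\|h\|_{L^2}^2$. So $\|h_t\|_{L^2}$ decays exponentially, and the claim follows.

(c) In rank one, $\Lambda_t(x,y)$ depends only on $d(x,y)$. By \eqref{Lambda} it changes by a bounded factor when $d$ changes by at most $1$. Also $\vol B_R\le C\vol(B_R\setminus B_{R-1})$. Hence
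\begin{equation}\label{max}
\Lambda_t\phi\le C\MM\phi\qquad\text{for }\phi\ge0.
\end{equation}
Let $g^\xi_t$ be the homogeneous solution starting at $g^\xi$. By Lemma \ref{normal} it satisfies $\dot v=-S_{par}v+O(\eps_0|v|)$ and $\dot u=O(|v|^2)$. So it converges exponentially, uniformly in $\xi$.

Put $e_s=\sup_{t\ge s}|g_t-g_s|^2$. For $s\ge3$, Theorem \ref{F} and \eqref{max} give
\[e_s\le C\MM|g_0-g^\xi|^2+Ce^{-cs}.\]
By Fatou's lemma, the means of $e_s$ over large spheres about any point $x$ have upper limit at most $Ce^{-cs}$. Comparing $g$ with its time translates gives $e_t\le\Lambda_{t-s}e_s$. Since $\sup\Lambda_t\to0$, it follows that $\limsup_{t\to\infty}e_t(x)\le Ce^{-cs}$ for every $s$. So $g_t$ converges pointwise, and hence smoothly on compact sets. The limit is Einstein by Theorem \ref{A}.

(d) Take any basepoints and any times tending to infinity. After translating by isometries of $\og$, a subsequence of the metrics $g_t$ converges smoothly on compact sets. The limit is a complete Einstein metric on $\IR^3$ with constant $\lambda$, so it is isometric to $\IH^3$. \qed

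\begin{proof}[Proof of Corollary \ref{D}]
Let $\mathcal H$ denote harmonic extension to $\IH^n$. Put $g_0=y^{-2}(dy^2+\mathcal H\gamma)$ and $g^\xi=y^{-2}(dy^2+\gamma(\xi))$. By \eqref{Y} and the normalization of $\gamma$, the metric $g^\xi$ is stationary. Jensen's inequality and the mean value property give
\[\MM|g_0-g^\xi|^2\le\mathcal H|\gamma-\gamma(\xi)|^2.\]
The right side tends to $0$ nontangentially at every Lebesgue point $\xi$ of $\gamma$. So $g_t$ converges to an Einstein metric $g$ by Theorem \ref{C}(c). By Theorem \ref{F} and \eqref{max}, $|g-g^\xi|^2\le C\mathcal H|\gamma-\gamma(\xi)|^2$.
\end{proof}

\subsection{Proof of Proposition \ref{E}}
We use the upper half-space model. Fix a small diagonal $u\in\NN$ with $u_{11}\ne u_{22}$. Let $\chi:\IR\to[0,1]$ have bounded derivatives, and on $[4^j+1,4^{j+1}]$ let it equal $0$ for even $j$ and $1$ for odd $j$. Start the flow at the metric whose value at height $y$ is $g_{\chi(-\log y)u}$.

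The solution is invariant under horizontal translations and coordinate reflections. So $Y$ is vertical and depends only on $y$ and $t$, and $\Psi_t$ preserves $\partial_{x_1}$ and $\partial_{x_2}$. Let $\varrho(t)=\log(|\partial_{x_1}|/|\partial_{x_2}|)$, computed in the Ricci flow at $o=(0,1)$. This equals the same quantity for $g_t$ at $\Psi_t(o)$. By \eqref{Ydecay}, $d(o,\Psi_t(o))\le C\sqrt t$.

Under $P_t(x,\cdot)$, the increment of $-\log y$ is Gaussian with mean $(n-1)t$ and variance $2t$. The kernels $\Theta$ and $\tilde m$ in \eqref{Lambda} have finite total mass. So for large $A$ and $t$, the measure $\Lambda_t(\Psi_t(o),\cdot)$ has arbitrarily small mass outside the set
\[\{|\log y+(n-1)t|\le A\sqrt t\,\}.\]
Apply Theorem \ref{F} with $g'=\og$ and with $g'=g_u$, at the two times $t=(4^j\pm 2A\,2^j)/(n-1)$. For large $j$, the function $\varrho$ is close to $0$ at one of these times and close to $\frac12(u_{11}-u_{22})$ at the other.

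So $\varrho$ does not converge. It changes by a fixed amount over an interval of length $O(\sqrt t)$, and $|\dot\varrho|\le C|\Ric-\lambda g|$. This proves the second assertion as well. \qed

\begin{thebibliography}{QSW}
\bibitem[Ah]{Ah} L. Ahlfors, \emph{Lectures on quasiconformal mappings}, 2nd ed., Amer. Math. Soc., 2006.
\bibitem[BL]{BL} E. Bahuaud, J. M. Lee, \emph{Low regularity Poincar\'e--Einstein metrics}, arXiv:1701.01481.
\bibitem[Ba1]{Ba1} R. Bamler, \emph{Stability of hyperbolic manifolds with cusps under Ricci flow}, arXiv:1004.2058.
\bibitem[Ba2]{Ba2} R. Bamler, \emph{Stability of symmetric spaces of noncompact type under Ricci flow}, arXiv:1011.4267.
\bibitem[BR]{BR} R. Buzano, M. Rupflin, \emph{Smooth long-time existence of harmonic Ricci flow on surfaces}, arXiv:1510.03643.
\bibitem[GT]{GT} G. Giesen, P. Topping, \emph{Existence of Ricci flows of incomplete surfaces}, arXiv:1007.3146.
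\bibitem[GL]{GL} C. R. Graham, J. M. Lee, \emph{Einstein metrics with prescribed conformal infinity on the ball}, Adv. Math. 87 (1991).
\bibitem[KL]{KL} H. Koch, T. Lamm, \emph{Geometric flows with rough initial data}, Asian J. Math. 16 (2012).
\bibitem[KY]{KY} K. Kr\"oncke, L. Yudowitz, \emph{Dynamical stability and instability of Poincar\'e--Einstein manifolds}, arXiv:2312.13011.
\bibitem[LY]{LY} H. Li, H. Yin, \emph{On stability of the hyperbolic space form under the normalized Ricci flow}, arXiv:0906.5529.
\bibitem[QSW]{QSW} J. Qing, Y. Shi, J. Wu, \emph{Normalized Ricci flows and conformally compact Einstein metrics}, arXiv:1106.0372.
\bibitem[SSS]{SSS} O. Schn\"urer, F. Schulze, M. Simon, \emph{Stability of hyperbolic space under Ricci flow}, arXiv:1003.2107.
\bibitem[Shi]{Shi} W.-X. Shi, \emph{Deforming the metric on complete Riemannian manifolds}, J. Differential Geom. 30 (1989).
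\bibitem[Sim]{Sim} M. Simon, \emph{Deformation of $C^0$ Riemannian metrics in the direction of their Ricci curvature}, Comm. Anal. Geom. 10 (2002).
\bibitem[Wu]{Wu} H. Wu, \emph{Stability of complex hyperbolic space under curvature-normalized Ricci flow}, arXiv:1106.0511.
\bibitem[Ye]{Ye} R. Ye, \emph{Ricci flow, Einstein metrics and space forms}, Trans. Amer. Math. Soc. 338 (1993).
\end{thebibliography}

\end{document}
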